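\documentclass[pra,aps,preprint,amsmath,amssymb]{revtex4-1}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Universal low-energy dynamics of $N$ bosons resonant with an impurity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ identical bosons and one impurity, at least as heavy as a boson, in 3-dimensional space. Each boson interacts with the impurity through a finite-range potential that has a zero energy resonance, so the system shows the Efimov effect. Three-body losses are described by an absorbing three-body potential. We prove that for every $N$ the low-energy dynamics is universal. It approaches, in the strong sense, the dynamics of a zero-range Hamiltonian that depends on the interactions through one complex number, the three-body parameter. No four-body or higher parameter is needed, and forces between four or more particles drop out however they are tuned. Without losses we obtain the same conclusion for transition amplitudes averaged over the three-body coupling constant. The proof rests on a new coercivity inequality for the Skorniakov--Ter-Martirosian operator, which is uniform in $N$.
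\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

When the wavelength of a quantum system greatly exceeds the range of its forces, one expects the forces to enter only through a few numbers. For two particles this is well understood. Near the threshold the binding energy obeys one of a short list of laws \cite{ks}, and a rescaled potential with a zero energy resonance converges to a point interaction that retains nothing of its shape \cite{aghh}.

For three particles with one resonant pair, Gridnev \cite{gridnev} proved that the ground state energy vanishes like $(\lambda-\lambda_{cr})/\ln(\lambda-\lambda_{cr})$ at the critical coupling, whatever the potentials. With two resonant pairs there are infinitely many bound states. This is the Efimov effect \cite{efimov,yafaev,sobolev}. The zero-range model \cite{stm} is then no longer fixed by two-body data, and one has to prescribe a boundary condition at the triple collision \cite{mf}. The constant in this condition is called the three-body parameter. For cold atoms it is complex, because three atoms can recombine and leave the trap \cite{bh,bhl}.

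The basic question about universality is whether the list of parameters ends here, or whether each additional particle brings a new one. Already for four bosons this was controversial. Calculations in \cite{phm,sdg} found that no four-body parameter is needed, while \cite{ytdf} argued for one; see Sec.~12 in \cite{ne}, the introduction of \cite{gridnev}, and \cite{mpk} for recent numerical work on larger clusters. For bosons resonant with an impurity the same question underlies the theory of the Bose polaron. At equal masses it was answered numerically for three bosons in \cite{yelp}, and larger clusters were compared in several models in \cite{blume}.

The rigorous results for many particles concern systems in which the Efimov singularity is absent. Zero-range limits are known in one and two dimensions \cite{ghl,gh}. In three dimensions zero-range Hamiltonians have been constructed for $N$ fermions and an impurity that is not too light \cite{cdfmt,ms}. For $N$ bosons and an impurity this was done in \cite{ft}, after adding a singular three-body repulsion that removes the Efimov singularity; for three particles a model of that kind was also obtained as a limit of regular interactions \cite{bcft}. To our knowledge, there is no system with the Efimov effect for which the three-body parameter has been proved to suffice for all $N$. We prove this here for bosons and an impurity.

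We use the following notation. The scalar product $(\cdot,\cdot)$ is linear in the second argument, $\|\cdot\|$ is the $L^2$ norm, and $\|\cdot\|_S$ is the $L^2$ norm over a set $S$. A function is called symmetric if it is invariant under permutations of the bosons. The letter $C$ stands for finite constants, which may depend on $N$.

Let $m_B$ and $m_I$ be the masses of a boson and of the impurity, and let $x_j\in\R^3$ be the position of the $j$-th boson relative to the impurity. In suitable units the kinetic energy without the center of mass is
\begin{equation}\label{kin}
(1-\nu)\sum_j p_j^2+\nu\Bigl(\sum_j p_j\Bigr)^2,\qquad p_j=-i\nabla_j,\qquad \nu=\frac{m_B}{m_B+m_I}.
\end{equation}
Throughout the paper $m_B\le m_I<\infty$, that is, $0<\nu\le 1/2$. We give $\R^{3N}$ the Euclidean structure in which (\ref{kin}) equals $-\Delta$. The norm $\rho$, the gradient $\nabla$ and the volume refer to this structure. For $I\subset\{1,\dots,N\}$ let
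\[
X_I=\{x:\ x_j=0\ \text{for all } j\in I\}
\]
be the set where the bosons in $I$ meet the impurity. Put $x_I=(x_j)_{j\in I}$ and let $y$ be the orthogonal projection of $x$ on $X_I$. Then $x\mapsto(x_I,y)$ is an isometry onto $\R^{3|I|}\oplus X_I$, where $\R^{3|I|}$ carries the structure of the system with $|I|$ bosons. We write $\rho_I$ for the norm of $x_I$.

On the space $\mathcal H$ of symmetric functions in $L^2(\R^{3N})$ consider
\begin{equation}\label{ham}
H^\eps=-\Delta+\eps^{-2}\sum_j V(x_j/\eps)+\eps^{-2}\sum_{i<j}W(x_i/\eps,x_j/\eps)+U^\eps .
\end{equation}
The interactions satisfy three requirements.
\begin{itemize}
\item[R1] $V$ is real, radial, bounded and compactly supported, and $-\Delta+V\ge0$ on $\R^3$. There is a zero energy resonance, that is, a positive solution $\psi_1$ of $(-\Delta+V)\psi_1=0$ that equals $1/|x|$ for large $|x|$.
\item[R2] $W$ is symmetric, bounded and compactly supported. Moreover $\im W\le0$, and $\im W<0$ on some nonempty open set.
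\item[R3] For each $\eps$, $U^\eps$ is a bounded symmetric function with $\im U^\eps\le0$. It vanishes at distances greater than $r_\eps$ from $\bigcup_{|I|=3}X_I$, where $r_\eps\to0$ as $\eps\to0$.
\end{itemize}
The term $U^\eps$ contains all forces between four or more particles. We assume nothing about its size or its dependence on $\eps$. If it is scaled like the other terms, then $H^\eps$ is unitarily equivalent to $\eps^{-2}H^1$. In this case $\eps\to0$ is the limit of long wavelengths and long times for one fixed Hamiltonian.

Let $\phi=\arcsin\nu$ and let $s_0$ be the positive root of
\begin{equation}\label{s0}
\frac{\sinh(s_0\phi)}{s_0\cosh(\pi s_0/2)}=\sin\phi\cos\phi .
\end{equation}
It is unique because the left side decreases from $\phi$ to $0$. For equal masses $s_0\approx0.414$. Efimov's outgoing and incoming waves on $\R^6$ are \cite{efimov}
\begin{equation}\label{waves}
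\varphi^\pm=\rho^{-2\pm is_0}\Phi,\qquad
\Phi=c_\Phi\sum_{j=1,2}\frac{\sinh\bigl(s_0(\pi/2-\theta_j)\bigr)}{\sin2\theta_j},\qquad \sin\theta_j=\frac{|x_j|}{\rho},
\end{equation}
where $c_\Phi>0$ normalizes $\Phi$ in $L^2$ of the unit sphere. They are harmonic off $X_1\cup X_2$. By (\ref{s0}) they behave like $q(y)/|x_j|+o(1)$ as $x_j\to0$, which is the boundary condition of a resonant pair. Theorem~\ref{th:three} below shows that the three-body problem with potentials $V,W$ has a zero energy solution that behaves like $\varphi^-+w_0\varphi^+$ at infinity. The reflection coefficient $w_0$ is unique and satisfies $|w_0|<1$. It is the three-body parameter; in the notation of \cite{bh}, $|w_0|=e^{-2\eta_*}$.

Our main result, Theorem~\ref{th:main}, says that as $\eps\to0$ the evolution $e^{-itH^\eps}$ depends on $V$, $W$, $U^\eps$ and $\eps$ only through $w_0\eps^{-2is_0}$. This holds for every $N$ and for arbitrarily weak losses. The case without losses is treated, in a weaker sense, in Theorem~\ref{th:elastic}.

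\section{Main Result}\label{sec:2}

We first define the limiting operator. Call a smooth function $b$ \emph{admissible} if $\nabla b$ is tangent to every $X_j$. For such $b$ one has, locally,
\begin{equation}\label{tang}
|\nabla b\cdot\nabla u|\le C\sum_j|x_j|\,|\nabla_ju| .
\end{equation}
Smooth functions of admissible functions are admissible. So is a smooth product $b_1(\rho_I)b_2(y)$ whose support misses all $X_l$ with $l\notin I$.

A \emph{test function} is a product $b\varphi$, where $b$ is admissible and has compact support missing all $X_l$ with $l\notin I$, and where
\[
\varphi=1\ \ (I=\emptyset),\qquad \varphi=|x_j|^{-1}\ \ (I=\{j\}),\qquad\text{or}\qquad \varphi=\varphi^\pm(x_I)\ \ (|I|=2).
\]
We put $H(b\varphi)=-\varphi\Delta b-2\nabla b\cdot\nabla\varphi$. This lies in $L^2$ by (\ref{tang}).

Let $\cW$ be the set of $u\in\mathcal H$ for which there exist $Hu\in\mathcal H$ and $A_I^\pm u\in L^2(X_I)$, $|I|=2$, such that for all test functions
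\begin{equation}\label{weak}
\int\bigl[u\,H(b\varphi)-b\varphi\,Hu\bigr]=
\begin{cases}
0,&|I|\le1,\\[2pt]
\pm2is_0\int_{X_I}b\,A_I^\mp u,&\varphi=\varphi^\pm(x_I).
\end{cases}
\end{equation}
We write $A^\pm u=(A^\pm_Iu)_I$ and $Au=(A^+u,A^-u)$. With the norm $\|u\|_\cW=\|u\|+\|Hu\|+\|Au\|$ the space $\cW$ is complete.

The functions $A^\pm_Iu$ are the coefficients of $\varphi^\pm(x_I)$ in $u$ at the triple collision $X_I$. Indeed, apply Green's formula to two test functions outside small tubes around the collision sets. The tubes around $X_j$ contribute nothing, and those around $X_I$ give the Wronskian of $\rho_I^{\pm is_0}$. Hence symmetrized test functions belong to $\cW$, and a term $b\varphi^\pm(x_I)$ contributes $b|_{X_I}$ to $A_I^\pm$ and nothing to the other amplitudes.

For $|w|<1$ let $H_w$ be the restriction of $H$ to
\[
D(H_w)=\{u\in\cW:\ A^+u=wA^-u\}.
\]
Let $(\mathcal U_\lambda u)(x)=\lambda^{3N/2}u(\lambda x)$.

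\begin{theorem}\label{th:main}
Let $N\ge2$ and $m_I\ge m_B$.

\textnormal{(a)} For every $|w|<1$ the operator $-iH_w$ generates a contraction semigroup on $\mathcal H$, and
\begin{equation}\label{scale}
H_{w\lambda^{2is_0}}=\lambda^2\,\mathcal U_\lambda H_w\,\mathcal U_\lambda^{-1}\qquad(\lambda>0).
\end{equation}

\textnormal{(b)} Assume R1--R3. Let $w_0$ be the three-body parameter of $V,W$, and put $w_\eps=w_0\eps^{-2is_0}$. Then for all $f\in\mathcal H$ and $t_0>0$
\begin{equation}\label{main}
\lim_{\eps\to0}\ \sup_{0\le t\le t_0}\bigl\|e^{-itH^\eps}f-e^{-itH_{w_\eps}}f\bigr\|=0 .
\end{equation}
\end{theorem}

We add four comments. 1) The number $w_0$ depends neither on $N$ nor on $U^\eps$. Two systems with the same masses and the same $w_0$ therefore have the same low-energy dynamics for every particle number. 2) The parameter cannot be dropped, since different $w$ give different domains. 3) By (\ref{scale}) each $H_w$ is covariant under the dilation by $e^{\pi/s_0}$, and (\ref{main}) describes a limit cycle in $\ln\eps$. No new period appears when particles are added. 4) The proof uses the flux identity of Theorem~\ref{th:flux} in Sec.~\ref{sec:3} and the three-body Theorem~\ref{th:three} in Sec.~\ref{sec:5}.

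\begin{proof}[Proof of Theorem~\ref{th:main}]
Eq.~(\ref{scale}) follows from the homogeneity of $\varphi^\pm$. Let $u\in\cW$, $f=(H-i)u$ and $a=A^+u-wA^-u$. Theorem~\ref{th:flux} gives
\begin{equation}\label{balance}
\|u\|^2+s_0\bigl(\|A^-u\|^2-\|wA^-u+a\|^2\bigr)=-\im(u,f).
\end{equation}
Hence for $|w|<1$ the map $\mathcal P_w:u\mapsto(f,a)$ is bounded below on $\cW$, and $-iH_w$ is dissipative.

Take a sequence $\eps\to0$ along which $w_\eps$ has a limit $w$. Fix $f\in\mathcal H$ and put $u^\eps=(H^\eps-i)^{-1}f$ and $W_I^\eps=\eps^{-2}W(x_I/\eps)$. Then
\begin{equation}\label{apriori}
\|u^\eps\|^2+\sum_{|I|=2}\int|\im W^\eps_I|\,|u^\eps|^2\le-\im(u^\eps,f).
\end{equation}
After passing to a subsequence, $u^\eps$ has a weak limit $u$ and the integrals in (\ref{apriori}) have limits $d_I^2$. We claim that $u\in D(H_w)$ and $Hu=f+iu$.

Let $b$ and $I$ be as in the definition of a test function. According as $|I|=0,1,2$, let $\psi^\eps$ be
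\[
1,\qquad \eps^{-1}\psi_1(x_j/\eps),\qquad \eps^{-2-is_0}\psi_2(x_I/\eps),
\]
where $\psi_2$ is the solution from Theorem~\ref{th:three}. These functions tend in $L^2_{loc}$ to $1$, $|x_j|^{-1}$ and $\varphi^-+w\varphi^+$, and the convergence survives the application of $|x_j|\nabla_j$. For small $\eps$ only the interactions within $I$ are present on the support of $b$. In particular $U^\eps$ vanishes there. Thus
\[
\int u^\eps\bigl(-\psi^\eps\Delta b-2\nabla b\cdot\nabla\psi^\eps\bigr)=\int b\psi^\eps(f+iu^\eps).
\]
By (\ref{tang}) we may pass to the limit. For $|I|\le1$ we get (\ref{weak}). For $|I|=2$ let $\ell^\pm(b)$ denote the left side of (\ref{weak}) with $\varphi=\varphi^\pm$ and $Hu=f+iu$. Then we get $\ell^-+w\ell^+=0$.

Now repeat the calculation for $|I|=2$ with the complex conjugate of $\psi^\eps$. It solves the three-body equation up to the term $2i(\im W_I^\eps)\overline{\psi^\eps}$. By the Schwarz inequality and (\ref{loss}),
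\[
(1-|w|^2)\,|\ell^+(b)|=|\ell^+(b)+\bar w\,\ell^-(b)|\le2d_I\sqrt{s_0(1-|w|^2)}\;\|b\|_{X_I}.
\]
So $\ell^\pm$ are represented by functions in $L^2(X_I)$. This proves the claim, together with the bound $s_0(1-|w|^2)\|A^-_Iu\|^2\le d_I^2$.

Since $\mathcal P_w$ is injective, $u$ does not depend on the subsequence. From (\ref{apriori}) and (\ref{balance}) with $a=0$,
\[
\limsup\|u^\eps\|^2+\sum_Id_I^2\le-\im(u,f)\le\|u\|^2+\sum_Id_I^2 .
\]
Therefore $u^\eps\to u$ in norm. We have shown that $H_w-i$ is onto and that $(H^\eps-i)^{-1}\to(H_w-i)^{-1}$ strongly.

For this $w$ the closed range of $\mathcal P_w$ contains all pairs $(f,0)$. Symmetrized test functions produce a dense set of symmetric families $a$. Hence $\mathcal P_w$ is a bijection. Interactions satisfying R1--R3 exist, so there is at least one such $w$. The operators $\mathcal P_w$ are bounded below and norm continuous on the disc $|w|<1$, so by the method of continuity all of them are bijections. Part (a) now follows from the Lumer--Phillips theorem, and $(H_w-i)^{-1}$ is holomorphic in $w$.

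By the Trotter--Kato theorem \cite{kato}, both semigroups in (\ref{main}) converge to $e^{-itH_w}$ along our sequence, strongly and uniformly on $[0,t_0]$. Every sequence $\eps\to0$ has a subsequence of this kind, which proves (b).
\end{proof}

\begin{remark}
All test functions vanish near the collisions of four or more particles, so the definition of $H_w$ imposes no boundary condition there. That none is needed is the content of Theorem~\ref{th:flux}. It is not a formal consequence of the high codimension of these sets, since the resonant pairs create an attraction of inverse square type around them. For three fermions and a light particle, numerical work shows that such an attraction does require a four-body parameter at certain mass ratios \cite{cmp}.
\end{remark}

We turn to self-adjoint Hamiltonians. Let $W=W_0+gW_1$, where $W_0$ and $W_1$ are real, symmetric, bounded and compactly supported. Suppose that $W_1\ge0$ and that $W_1>0$ on a nonempty open set. Let $V$ satisfy R1, and let $U^\eps$ be real, independent of $g$ and as in R3. Denote the operator (\ref{ham}) by $H^\eps(g)$.

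\begin{theorem}\label{th:elastic}
For $t\ge0$ the function $w\mapsto e^{-itH_w}$ has a weakly continuous extension $S_w(t)$ to $|w|\le1$. The three-body parameter $w_0(g)$, defined for $\im g<0$, continues analytically across the real axis, where $|w_0(g)|=1$. For all $f,f'\in\mathcal H$ and $\gamma\in L^1(\R)$,
\[
\lim_{\eps\to0}\int_\R\gamma(g)\Bigl(f',\bigl[e^{-itH^\eps(g)}-S_{w_0(g)\eps^{-2is_0}}(t)\bigr]f\Bigr)\,dg=0 .
\]
\end{theorem}

\begin{proof}
The function $F(w)=(f',e^{-itH_w}f)$ is holomorphic in the disc, being a bounded limit of matrix elements of powers of resolvents. If $f$ is smooth and compactly supported off $\bigcup X_j$, then $\|e^{-itH_w}f-e^{-it'H_w}f\|\le|t-t'|\,\|\Delta f\|$ for all $w$. By (\ref{scale}) and density, for any $f,f'$ we get $F(we^{i\tau})-F(w)\to0$ uniformly in $w$ as $\tau\to0$. Since $F(rw)$ is a Poisson average of the rotations of $F$, it converges uniformly as $r\to1$. This gives $S_w(t)$. The assertion about $w_0(g)$ is proved at the end of Sec.~\ref{sec:5}.

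The matrix element in the theorem is holomorphic for $\im g<0$, continuous up to the real axis, and bounded by $2\|f\|\|f'\|$. By Theorem~\ref{th:main} it tends to zero at each point with $\im g<0$. So the assertion holds when $\gamma$ is a Poisson kernel, and these kernels span a dense subspace of $L^1(\R)$.
\end{proof}

\begin{remark}
The weight $\gamma$ may be concentrated on an arbitrarily short interval. We do not prove that the average can be omitted, or that $S_w(t)$ is unitary for $|w|=1$. Our theorems concern the dynamics and do not assert convergence of individual eigenvalues. They also leave open the case of $N$ identical bosons with all pairs resonant.
\end{remark}

\section{The Flux Identity}\label{sec:3}

In this section we show that probability can be lost or gained only at triple collisions.

\begin{theorem}\label{th:flux}
For every $u\in\cW$,
\begin{equation}\label{flux}
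\im(u,Hu)=s_0\bigl(\|A^+u\|^2-\|A^-u\|^2\bigr).
\end{equation}
\end{theorem}

The proof is an induction on the number $k$ of bosons that meet the impurity, and it needs a local statement. We work on $\R^{3k}\oplus\R^m\ni(x,y)$, where $y$ is a free variable and $\rho$ is the norm of $x$. The sets $X_I$ and the test functions are defined as before. For a symmetric open set $\Omega$, the space $\cW(\Omega)$ is defined by (\ref{weak}) with test functions supported in $\Omega$. In the larger space $\cW'(\Omega)$ we allow $Hu=f_0+\operatorname{div}_yf_1$ with $f_0,f_1\in L^2(\Omega)$. Its norm is the infimum of $\|u\|+\|f_0\|+\|f_1\|+\|Au\|$.

If $b$ is a symmetric admissible cutoff and $\nabla b\cdot\nabla u\in L^2$, then
\begin{equation}\label{leibniz}
H(bu)=bHu-2\nabla b\cdot\nabla u-u\Delta b,\qquad A(bu)=bAu .
\end{equation}
To see this, multiply the test function by $b$ and integrate by parts along $\nabla b$. There are no boundary terms, because the component of $\nabla b$ normal to $X_j$ is $O(|x_j|)$.

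For $k=1$ and $m=0$, the operator $H$ on $\cW$ is the point interaction $h_1$ with infinite scattering length \cite{aghh}. It is self-adjoint and nonnegative. Its domain consists of the functions $v+qe^{-|x|}/(4\pi|x|)$, where $v$ is in the Sobolev space of order two and $v(0)=q/4\pi$.

Let $\mathcal D$ be the set of symmetric finite sums of compactly supported functions of two kinds. Those of the first kind are smooth and supported off $\bigcup X_j$. Those of the second kind are smooth functions on some $X_j$ with values in $D(h_1)$, supported off the other $X_l$. For $m=0$ and $u\in\mathcal D$ we have, as distributions,
\begin{equation}\label{charge}
-\Delta u=Hu+\sum_jq\,\delta(x_j).
\end{equation}
Here the \emph{charge} $q$ is a smooth, symmetric, compactly supported function of the remaining $k-1$ positions. It vanishes when one of them is close to zero. The next lemma is proved in Sec.~\ref{sec:4}.

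\begin{lemma}\label{lem:hardy}
Let $m=0$ and $u\in\mathcal D$. If $k\ge2$, then $\|u\|\le C\|(H+1)u\|$. If $k\ge3$ and $0\le\alpha\le1$, then $\|\rho^{\alpha-3/2}q\|_{X_1}\le C\|\rho^\alpha Hu\|$.
\end{lemma}

\begin{proposition}\label{prop}
The following holds for all $k,m\ge0$.

\textnormal{(i)} If $\Omega'\Subset\Omega$, the maps $u\mapsto\nabla_yu$ and $u\mapsto|x_j|\nabla_ju$ are bounded from $\cW'(\Omega)$ to $L^2(\Omega')$, and the map $u\mapsto u$ is compact.

\textnormal{(ii)} Eq.~(\ref{flux}) holds for every compactly supported $u\in\cW(\Omega)$.

\textnormal{(iii)} If in addition $Au=0$, there are $u_l\in\mathcal D$, supported in any given neighborhood of the support of $u$, with $u_l\to u$ and $Hu_l\to Hu$ in $L^2$.
\end{proposition}

\begin{proof}
For $k=0$ this is standard elliptic theory. Let $k\ge1$, and assume the proposition for fewer bosons and all $m$. Fix a smooth real $\chi$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and put $\chi_r=\chi(\rho/r)$.

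\emph{Step 1: the region $\rho>0$.} At a point with $\rho>0$ the set $I=\{j:x_j=0\}$ has fewer than $k$ elements. A small neighborhood of the point lies in the model space $\R^{3|I|}\oplus X_I$ and meets no other $X_l$. So (i) holds when the closure of $\Omega'$ lies in $\{\rho>0\}$.

If $u$ has compact support in $\{\rho>0\}$, choose real symmetric admissible cutoffs with $\sum_lb_l^2=1$ near this support, each supported in disjoint permuted copies of one such neighborhood. By (\ref{leibniz}), $\sum_l\im(b_lu,H(b_lu))=\im(u,Hu)$. This gives (ii) for $u$. Approximating each $b_l^2u$ and symmetrizing gives (iii) for $u$.

Let $S_r=\{r<\rho<2r\}$ and $S_r'=\{r/2<\rho<4r\}$. Scaling (i) gives
\begin{equation}\label{shell}
r\|\nabla_yu\|_{S_r}+\sum_j\bigl\||x_j|\nabla_ju\bigr\|_{S_r}\le C\bigl(\|u\|+r^2\|f_0\|+r\|f_1\|+r\|Au\|\bigr),
\end{equation}
where the norms on the right are taken over $S_r'$. This holds first with the restrictions $|y-y_0|<r$ on the left and $|y-y_0|<2r$ on the right. Summing the squares over $y_0$ removes the restrictions. For $f_1=0$ it follows that
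\begin{equation}\label{comm}
\|[H,\chi_r]u\|\le C\bigl(r^{-2}\|u\|_{S'_r}+\|Hu\|_{S'_r}+r^{-1}\|Au\|_{S'_r}\bigr).
\end{equation}
Applying what we have proved to $\chi_ru$ and letting $r\to0$, we obtain two criteria for compactly supported $u\in\cW(\Omega)$:
\begin{equation}\label{crit}
\rho^{-1}u\in L^2\ \Rightarrow\ \text{(ii)},\qquad\qquad Au=0,\ \ \rho^{-2}u\in L^2\ \Rightarrow\ \text{(iii)}.
\end{equation}
For the first one, note that the commutator is supported in $S_r$ and that $\|u\|_{S'_r}=o(r)$. Letting $r\to\infty$ in (\ref{comm}) shows that compactly supported functions are dense in $\cW(\R^{3k})$.

In Steps 2--5 we take $m=0$ and prove, for $u\in\cW(\R^{3k})$,
\begin{equation}\label{global}
\|\rho^{-\sigma}u\|\le C\bigl(\|(H+1)u\|+\|Au\|\bigr).
\end{equation}
Here $\sigma=0$ and $\sigma=1/4$ are allowed for all $k$; $\sigma=1$ is allowed if $k\ge3$; and $\sigma=2$ is allowed if $k\ge2$ and $Au=0$. For $k=1$, (\ref{global}) and (\ref{flux}) follow from the description of $h_1$. So let $k\ge2$. We first prove (\ref{global}) with $C\|u\|_\cW$ on the right.

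\emph{Step 2: the angular operator.} Let $d=3k$. Let $D(L)$ consist of the symmetric functions $\Psi$ on the unit sphere for which $\rho^{1-d/2}\Psi$ belongs to $\cW(\{r<\rho<R\})$ for all $0<r<R<\infty$. Define $L\Psi$ and $a\Psi=(a^+\Psi,a^-\Psi)$ by
\[
H(\rho^{1-d/2}\Psi)=\rho^{-1-d/2}L\Psi,\qquad A^\pm(\rho^{1-d/2}\Psi)=\rho^{3-d/2\mp is_0}a^\pm\Psi .
\]
For $k=2$ there are no triple collisions in $\{\rho>0\}$, and $a$ is absent. By (\ref{leibniz}), $H(\rho^{1-d/2+s}\Psi)=\rho^{-1-d/2+s}(L-s^2)\Psi$.

As is usual for conical problems \cite{kondratiev}, we use the Mellin transform. Let $u\in\cW$ have compact support in $\{\rho>0\}$ and put $\Psi_s=\int_0^\infty\rho^{d/2-1-s}u\,d\rho/\rho$. Then $\rho^{1-d/2+s}\Psi_s$ is an integral of dilates of $u$. Hence $\Psi_s\in D(L)$ and
\begin{equation}\label{mellin}
(L-s^2)\Psi_s=\int_0^\infty\rho^{d/2+1-s}Hu\,\frac{d\rho}\rho,\qquad
a^\pm\Psi_s=\int_0^\infty\rho^{d/2-3\pm is_0-s}A^\pm u\,\frac{d\rho}\rho .
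\end{equation}

\emph{Step 3: two bosons.} By (i) and (ii) in $\{\rho>0\}$, the operator $L$ is symmetric and its domain is compactly embedded in $L^2$. If $\Psi\in D(L^*)$, then (\ref{mellin}) with $s=0$, applied to symmetrized test functions, shows that $\rho^{-2}\Psi$ satisfies (\ref{weak}) in $\{\rho>0\}$. So $L$ is self-adjoint and has compact resolvent. We claim that its only eigenvalue in $(-\infty,1]$ is $-s_0^2$, with eigenspace spanned by $\Phi$.

This is Efimov's calculation. Let $L\Psi=s^2\Psi$ with $s$ imaginary or $0<s\le1$. We may assume that $\Psi$ transforms under rotations like a spherical harmonic $Y_\ell$. By homogeneity and covariance, $u=\rho^{s-2}\Psi$ solves (\ref{charge}) with $Hu=0$ and with $q(x)$ a multiple of $|x|^{s-1}Y_\ell$. The equation holds on all of $\R^6$, since no distribution supported at the origin has degree $s-4$. It determines $u$ from $q$, since no harmonic function on $\R^6$ has degree $s-2$.

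If $s=1$ and $\ell=0$, then $u$ is a multiple of $|x_1|^{-1}+|x_2|^{-1}$, which violates the boundary condition at $X_1$. In the other cases $\hat q$ is a nonzero multiple of $|p|^{-2-s}Y_\ell$, understood as a principal value if $s=1$. The boundary condition in momentum space (Eq.~(\ref{stm}) below) then reads
\[
\sqrt{1-\nu^2}=\frac1\pi\int_0^\infty dr\,r^{-s}\int_{-1}^1\frac{P_\ell(\xi)\,d\xi}{1+r^2+2\nu r\xi},
\]
where $P_\ell$ is the Legendre polynomial. For $\ell\ge1$ we may subtract $P_\ell(\xi)/(1+r^2)$ from the inner integrand. The modulus of the right side is then at most $\frac2\pi\int_0^\infty r^{1-\re s}(1+r^2)^{-2}dr\le\frac12$, so there is no solution. For $\ell=0$ the right side equals $\sin(s\phi)/[\nu s\cos(\pi s/2)]$. This is at least $1$ for $0\le s<1$, and for imaginary $s$ we recover (\ref{s0}). The claim follows.

Let $\Psi_0=\Phi,\Psi_1,\dots$ be an orthonormal eigenbasis, with eigenvalues $s_l^2\ge s_1^2>1$ for $l\ge1$. For $u\in\cW(\R^6)$ put $t=\ln\rho$ and expand
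\[
u=\rho^{-2}\sum_lv_l(t)\Psi_l,\qquad Hu=\rho^{-4}\sum_lg_l(t)\Psi_l .
\]
Then $\|u\|^2=\sum\|e^tv_l\|^2$ and $\|Hu\|^2=\sum\|e^{-t}g_l\|^2$. By the polarized form of (ii) in $\{\rho>0\}$,
\[
-v_0''-s_0^2v_0=g_0,\qquad -v_l''+s_l^2v_l=g_l\quad(l\ge1).
\]
For $l\ge1$, no nonzero combination of $e^{\pm s_lt}$ belongs to $e^tL^2+e^{-t}L^2$. Hence $v_l=(2s_l)^{-1}e^{-s_l|\cdot|}*g_l$, and $\|e^{-t}v_l\|\le(s_1^2-1)^{-1}\|e^{-t}g_l\|$. For $l=0$,
\[
v_0(t)=e^{is_0t}A^+u+e^{-is_0t}A^-u-\frac1{s_0}\int_{-\infty}^t\sin\bigl(s_0(t-t')\bigr)g_0(t')\,dt',
\]
where the two constants are identified by (\ref{weak}) with radial $b$. Thus
\[
\bigl\|\rho^{-2}(u-\varphi^+A^+u-\varphi^-A^-u)\bigr\|\le C\|Hu\|,
\]
which gives the required bounds. For compactly supported $u$, integration by parts in $t$ gives $\im(u,Hu)=\lim_{t\to-\infty}\im\bar v_0v_0'$. This is (\ref{flux}) for $k=2$ and $m=0$.

\emph{Step 4: three or more bosons.} We first show that
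\begin{equation}\label{nochannel}
L\Psi=s^2\Psi,\quad a\Psi=0,\quad|\re s|\le1\quad\Longrightarrow\quad\Psi=0 .
\end{equation}
We may assume $\re s\ge0$. Put $\alpha=1-\re s$, $u=\rho^{1-d/2+s}\Psi$ and $u_R=\chi_1(1-\chi_R)u$. By homogeneity $\|\rho^\alpha Hu_R\|$ stays bounded as $R\to\infty$. By Step 1, $u_R$ is a limit of elements of $\mathcal D$ as in (iii). By Lemma~\ref{lem:hardy} their charges converge. So $u_R$ satisfies (\ref{charge}) with a charge $q_R$, and $\|\rho^{\alpha-3/2}q_R\|$ stays bounded.

In the region $2<\rho<R$ the function $q_R$ equals the charge $q$ of $u$, which is homogeneous of degree $2-d/2+s$ on a space of dimension $d-3$. Unless $q=0$, the quantity $\|\rho^{\alpha-3/2}q_R\|^2$ grows at least like $\ln R$. Hence $q=0$, and $u$ is harmonic in $\{\rho>0\}$. A nonzero harmonic $u$ requires $s\ge d/2-1>1$. This proves (\ref{nochannel}).

Next, for all $\Psi\in D(L)$ and $|\re s|\le1$,
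\begin{equation}\label{sphere}
\|\Psi\|\le C\bigl(\|(L-s^2)\Psi\|+\|a\Psi\|\bigr).
\end{equation}
Otherwise there is a sequence of pairs $(\Psi,s)$ with $\|\Psi\|=1$ along which the bracket tends to zero. The functions $\rho^{1-d/2+s}\Psi$ are bounded in $\cW$ of every shell, so they are precompact in $L^2(S_1)$. This forces $\im s$ to stay bounded, since otherwise a subsequence would tend weakly to zero. A limit point contradicts (\ref{nochannel}).

From (\ref{sphere}), (\ref{mellin}) and Plancherel's theorem we get, for $u$ compactly supported in $\{\rho>0\}$,
\begin{equation}\label{weighted}
\|\varpi\rho^{-1}u\|\le C\bigl(\|\varpi\rho Hu\|+\|\varpi Au\|\bigr)
\end{equation}
with $\varpi=\rho^{-\beta}$, uniformly in $|\beta|\le1$.

Now let $u\in\cW$ be supported in the unit ball. Let $\varpi=e^{-\vartheta(t)}$, $t=\ln\rho$, where $|\vartheta'|\le1$, $|\vartheta''|\le\tau^{-2}$ and $\varpi=O(\rho)$ at the origin. Choose a quadratic partition of unity in $t$ whose members have supports of length $2\tau$. On each support $\varpi$ is comparable, with absolute constants, to a multiple of some $\rho^{-\beta}$. Apply (\ref{weighted}) to each piece and sum the squares. By (\ref{shell}) the commutators contribute at most
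\[
C\tau^{-1}\bigl(\|\varpi\rho^{-1}u\|+\|\varpi\rho Hu\|+\|\varpi Au\|\bigr).
\]
The first term is finite and can be absorbed for a fixed large $\tau$. So (\ref{weighted}) holds for these $u$ and $\varpi$.

Take $\varpi$ comparable to $\min(1,\rho/r)$ and let $r\to0$. This gives $\|\rho^{-1}u\|\le C\|u\|_\cW$. If $Au=0$, take $\varpi$ comparable to $\min(\rho^{-1},\rho/r^2)$ to get $\|\rho^{-2}u\|\le C\|u\|_\cW$. The restriction on the support is removed with (\ref{comm}).

\emph{Step 5: end of the proof of (\ref{global}).} It remains to treat $\sigma=0$. We add a variable, following Agmon \cite{agmon}. Apply (\ref{shell}) with $m=1$ to $e^{iy}u$, taking $f_0=0$ and $f_1=-ie^{iy}(H+1)u$. The result is
\begin{equation}\label{tight}
\|u\|_{S_r}\le C\bigl(r^{-1}\|u\|_{S_r'}+\|(H+1)u\|_{S_r'}+\|Au\|_{S_r'}\bigr).
\end{equation}
Suppose that $\|u_l\|=1$, $(H+1)u_l\to0$ and $Au_l\to0$. No mass escapes to infinity by (\ref{tight}), and none concentrates at the origin by Steps 3 and 4. By Step 1 a subsequence converges in norm to some $u\ne0$ with $(H+1)u=0$ and $Au=0$. Steps 3 and 4 give $\rho^{-2}u\in L^2$. After a cutoff at infinity, (\ref{crit}) shows that $u$ is a graph limit of elements of $\mathcal D$. Lemma~\ref{lem:hardy} then gives $u=0$, a contradiction.

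\emph{Step 6: arbitrary $m$.} Near a point $(0,y_0)$, multiply $u\in\cW'(\Omega)$ by $1-\chi_r$ and by a cutoff $b(y)$. The first commutator is controlled by Step 1. The second equals $u\Delta b-2\operatorname{div}_y(u\nabla b)$, directly from (\ref{weak}). So we may assume that $u$ has compact support.

Let $\hat u(\cdot,\eta)$ be the Fourier transform in $y$. Test functions of product form show that it belongs to $\cW(\R^{3k})$. With $\kappa^2=1+\eta^2$ it satisfies $(H+\kappa^2)\hat u=\hat u+\hat f_0+i\eta\cdot\hat f_1$. Scaling (\ref{global}) gives
\[
\kappa^{1-\sigma}\|\rho^{-\sigma}\hat u\|\le C\bigl(\kappa^{-1}\|(H+\kappa^2)\hat u\|+\|A\hat u\|\bigr).
\]
We square this and integrate over $\eta$. The case $\sigma=0$ bounds $\nabla_yu$. The case $\sigma=1/4$ and Step 1 give compactness. Summing (\ref{shell}) over dyadic $r$ bounds $|x_j|\nabla_ju$. This proves (i).

For $k\le2$, (ii) follows by integrating (\ref{flux}) over $\eta$. For $k\ge3$ it follows from the case $\sigma=1$ and (\ref{crit}). For $k=1$, (iii) is obtained by mollifying in $y$. For $k\ge2$ it follows from the case $\sigma=2$, with $f_1=0$, and (\ref{crit}).
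\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flux}]
Use (ii) with $k=N$ and $m=0$, and the density of compactly supported functions shown in Step 1.
\end{proof}

\section{Coercivity of the Skorniakov--Ter-Martirosian Operator}\label{sec:4}

Let $n\ge1$ and $\kappa\ge0$. For $p=(p_1,\dots,p_n)\in\R^{3n}$ and $k\in\R^3$ put $P=\sum_jp_j$ and
\[
E(p)=(1-\nu)\Bigl(\sum_jp_j^2+\nu P^2\Bigr)+\kappa^2,\qquad D(k,p)=(k+\nu P)^2+E(p).
\]
Thus $D-\kappa^2$ is the kinetic energy (\ref{kin}) of $n+1$ bosons. The Skorniakov--Ter-Martirosian operator is
\[
T=\sqrt E-\sum_{j=1}^nG_j,\qquad (G_j\xi)(p)=\frac1{2\pi^2}\int\frac{\xi(p_1,\dots,p_{j-1},k,p_{j+1},\dots,p_n)}{D(k,p)}\,dk .
\]
Its quadratic form is not positive, because of the Efimov effect. Positivity is restored if the charge vanishes at triple collisions and the form is taken with a suitable weight. Let $\omega(p)=\sum_j|p_j|^{-2}$.

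\begin{theorem}\label{th:coercive}
Let $0<\nu\le1/2$. Suppose that either $\kappa=0$, $n\ge2$ and $0\le\alpha\le1$, or $\kappa>0$, $n\ge1$ and $\alpha=0$. If $\xi$ is a Schwartz function with $\int\xi\,dp_j=0$ for every $j$, then
\begin{equation}\label{coercive}
\re\bigl(\omega^\alpha E\,\xi,\,T\xi\bigr)\ge\frac1{500}\int\omega^\alpha E^{3/2}|\xi|^2\,dp .
\end{equation}
\end{theorem}

The shift of variables and the splitting by parity in the proof come from \cite{cdfmt}. Schur tests that produce a factor $p_j^2$, and can therefore be summed over $j$, were used for fermions in \cite{ms}. The new ingredients are the multiplier $\omega^\alpha E$ and the cancellation (\ref{cancel}).

\begin{proof}
\emph{Reduction to one variable.} Fix $j$ and the momenta $p_i$, $i\neq j$, and write $p$ for $p_j$. Put $Q=\sum_{i\ne j}p_i$ and
\[
c^2=1-\nu^2,\qquad z=\frac{\nu Q}{1+\nu},\qquad e_0=(1-\nu)\sum_{i\ne j}p_i^2+\frac{\nu(1-\nu)}{1+\nu}Q^2+\kappa^2 .
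\]
Almost everywhere $e_0>0$, and by scaling we may take $e_0=1$. With $\tilde p=p+z$ and $\tilde k=k+z$ we then have
\[
D=\tilde p^2+\tilde k^2+2\nu\,\tilde p\cdot\tilde k+1,\qquad E(p)=c^2\tilde p^2+1,\qquad c^2z^2\le\nu .
\]
In particular $D=(\tilde k+\nu\tilde p)^2+E(p)=(\tilde p+\nu\tilde k)^2+E(k)$.

Let $\delta^{-2}=\sum_{i\ne j}|p_i|^{-2}$. Up to a factor independent of $p$, the weight $\omega^\alpha$ equals $\Lambda(p)=(1+\delta^2/p^2)^\alpha$. (For $\alpha=0$ the number $\delta$ plays no role.) We write $G$ for $G_j$ and bound $\re(\Lambda E\xi,G\xi)$ in terms of
\[
I_1=\int p^2\Lambda E^{1/2}|\xi|^2dp,\qquad I_2=\int\tau\Lambda E^{3/2}|\xi|^2dp,\qquad\tau=\frac{\delta^2}{p^2+\delta^2}=\frac{|p_j|^{-2}}{\omega}.
\]
These quantities can be summed over $j$, because $\sum_jp_j^2\le2E$ and $\sum_j|p_j|^{-2}/\omega=1$.

\emph{The cancellation.} We have
\begin{equation}\label{cancel}
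E(p)+E(k)=c^2D+1+\nu^2-2\nu c^2\,\tilde p\cdot\tilde k .
\end{equation}
The term $c^2D$ contributes to $\re(E\xi,G\xi)$ a multiple of $|\int\xi\,dp|^2$, which is zero. Therefore
\[
\re(E\xi,G\xi)=\frac{1+\nu^2}2(\xi,G\xi)-\nu c^2(\tilde p\,\xi,G\tilde p\,\xi),
\]
with a sum over the three components of $\tilde p$. Write $G=G_+-G_-$, where $G_+$ and $G_-$ have the kernels
\[
\frac1{2\pi^2}\int_0^\infty e^{-t(\tilde p^2+\tilde k^2+1)}\cosh(2\nu t\,\tilde p\cdot\tilde k)\,dt,\qquad
\frac1{2\pi^2}\int_0^\infty e^{-t(\tilde p^2+\tilde k^2+1)}\sinh(2\nu t\,\tilde p\cdot\tilde k)\,dt .
\]
Both operators are nonnegative, as the power series show. By the Schwarz inequality for $G_-$,
\[
(\tilde p\,\xi,G_-\tilde p\,\xi)\le\frac{1+\nu^2}{c^2}(p\,\xi,G_-p\,\xi)+\frac{1+\nu^2}{2\nu^2}z^2(\xi,G_-\xi).
\]
Since $c^2z^2\le\nu$, the total coefficient of $(\xi,G_-\xi)$ is nonpositive. For $\nu\le1/2$ we obtain
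\begin{equation}\label{split}
\re(E\xi,G\xi)\le\frac58(\xi,G_+\xi)+\frac58(p\,\xi,G_-p\,\xi).
\end{equation}

\emph{The odd part.} As an operator, $G_-$ increases if we drop the factor $e^{-t}$ and replace $2\nu$ by $1$. The resulting kernel is
\[
\frac1{2\pi^2}\sum_{l\ \rm odd}\frac{(\tilde p\cdot\tilde k)^l}{(\tilde p^2+\tilde k^2)^{l+1}} .
\]
Each term is the product of a radial and an angular kernel. The angular kernel has norm $4\pi/3$ for $l=1$ and at most $4\pi/(l+1)$ in general. The radial kernel is bounded by $J_l|\tilde p|$, where $J_l=\int_0^\infty r^l(1+r^2)^{-l-1}dr$; this is the Schur test with $|\tilde p|^{-2}$. We have $J_1=1/2$, $J_3=1/12$ and $J_{l+2}\le J_l/4$. Put $c_0=\sqrt3/2\le c$. Then
\begin{equation}\label{odd}
G_-\le\frac2\pi\Bigl(\frac16+\frac1{48}+\frac1{216}\Bigr)\frac{\sqrt E}{c_0}\le\frac17\sqrt E,\qquad\text{so}\qquad(p\,\xi,G_-p\,\xi)\le\frac17I_1 .
\end{equation}

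\emph{The even part.} Let $F(k)=k^2\Lambda(k)E(k)$, $B=\sqrt{E(p)}\ge1$ and $D_\pm=(\tilde k\pm\nu\tilde p)^2+B^2$. The integral of a product of translates of symmetric decreasing functions is largest when their centers coincide \cite{ll}. Hence
\begin{align*}
\frac1{2\pi^2}\int\frac{dk}{D_\pm\,(k^2+\delta^2)E(k)}
&\le\frac2\pi\int_0^\infty\frac{r^2\,dr}{(r^2+B^2)(r^2+\delta^2)(1+c_0^2r^2)}\\
&=\frac1{(B+\delta)(1+c_0B)(1+c_0\delta)}\le\frac{\mu(\delta)}B,
\end{align*}
where
\[
\mu(\delta)=\sup_{B\ge1}\frac B{(B+\delta)(1+c_0B)(1+c_0\delta)},\qquad\mu(0)=\frac1{1+c_0}<0.536 .
\]
Since $k^2\Lambda=(k^2)^{1-\alpha}(k^2+\delta^2)^\alpha$, H\"older's inequality gives
\begin{equation}\label{schur}
\frac1{2\pi^2}\int\frac{dk}{D_\pm F(k)}\le\frac M{\sqrt{E(p)}},\qquad M=\mu(0)^{1-\alpha}\mu(\delta)^\alpha .
\end{equation}
The kernel of $G_+$ is $(D_+^{-1}+D_-^{-1})/4\pi^2$. So the Schur test with $1/F$ yields
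\begin{equation}\label{even}
(\xi,G_+\xi)\le MI_1 .
\end{equation}

\emph{The weight.} By (\ref{schur}) and the Schwarz inequality,
\[
\sqrt{E(p)}\,|G\xi(p)|^2\le\frac M{2\pi^2}\int\frac{F(k)|\xi(k)|^2}{D}\,dk .
\]
By rearrangement, $\frac1{2\pi^2}\int p^{-2}D^{-1}dp\le E(k)^{-1/2}$. Hence $\int p^{-2}\sqrt E\,|G\xi|^2dp\le MI_1$. The inequality $\sinh\alpha t\le\alpha\sinh t$ for $t\ge0$ gives $(\Lambda-1)^2/\Lambda\le\alpha^2\tau\delta^2/p^2$. With $x=\alpha\delta$ and any $\beta>0$ we get
\begin{equation}\label{weight}
\bigl|((\Lambda-1)E\xi,G\xi)\bigr|\le x\sqrt{MI_1I_2}\le\beta I_2+\frac{x^2M}{4\beta}I_1 .
\end{equation}

\emph{Summation.} Combine (\ref{split}), (\ref{odd}), (\ref{even}) and (\ref{weight}), integrate over the other momenta, and sum over $j$. The result is
\[
\sum_j\re(\omega^\alpha E\xi,G_j\xi)\le\Theta\int\omega^\alpha E^{3/2}|\xi|^2,\qquad
\Theta=\beta+\frac5{28}+\sup_\delta M\Bigl(\frac54+\frac{x^2}{2\beta}\Bigr),
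\]
where the supremum is over the values of $\delta$ that occur. It remains to choose $\beta$ so that $\Theta\le0.998$. We use $5/28<0.179$ and $\frac54\mu(0)<0.670$. If $\alpha=0$, any small $\beta$ will do. So let $\alpha>0$ and $\kappa=0$.

Suppose $n\ge3$. Then $\delta^{-2}\ge4/\sum_{i\ne j}p_i^2\ge2$. In this range the supremum defining $\mu$ is attained at $B=1$, so
\[
\mu(0)/\mu(\delta)=(1+\delta)(1+c_0\delta)\ge e^{1.4\,\delta}.
\]
The logarithm of the product is concave, so the inequality need only be checked at $\delta=0$ and at $\delta=2^{-1/2}$, where it reads $2.75\ldots\ge2.69\ldots$. Thus $M\le\mu(0)e^{-1.4x}$. For $0\le x\le2^{-1/2}$ we have $e^{1.4x}\ge1+1.4x+0.98x^2\ge1+2.8x^2$. With $\beta=1/7$ this gives
\[
\Theta\le\frac17+\frac5{28}+\frac54\mu(0)<0.992 .
\]

Suppose $n=2$. Then $\delta^2=(1+\nu)/(1+\nu-2\nu^2)$ is a constant in $[1,3/2]$. By the inequality of arithmetic and geometric means,
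\[
1/\mu(\delta)\ge\bigl(1+\sqrt{c_0\delta}\bigr)^2(1+c_0\delta)\ge(1+c_0)e^{1.2\,\delta}.
\]
Again the last inequality need only be checked at the endpoints, where it reads $6.95\ldots\ge6.19\ldots$ and $8.49\ldots\ge8.11\ldots$. Put $v=e^{-0.6x}$. Then $M\le\mu(0)v^2$ and $v^2\ge e^{-1.47}>0.229$. Also $1.2\,xv\le1-v^2$, because $t\le\sinh t$. With $\beta=x\sqrt{M/2}$ we get
\[
\Theta=\frac5{28}+\frac54M+x\sqrt{2M}\le0.179+0.670\,v^2+0.863\,(1-v^2)<0.998 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hardy}]
Let $n+1$ be the number of bosons and $f=(H+\kappa^2)u$. We use the Fourier transform $\hat u=\int e^{-i\sum p_j\cdot x_j}u\prod dx_j$. By (\ref{charge}),
\begin{equation}\label{uhat}
D(k,p)\,\hat u(k,p)=\hat f(k,p)+\hat q(p)+\sum_{j=1}^n\hat q(p_1,\dots,p_{j-1},k,p_{j+1},\dots,p_n).
\end{equation}
Let $\kappa>0$. Near $X_1$ we have $u=q/(4\pi|x_1|)+o(1)$, while $\hat q(p)/D$ is the transform of $e^{-\sqrt E|x_1|}q/(4\pi|x_1|)$. The difference of these two functions has the trace $\sqrt E\,q/4\pi$ on $X_1$. Computing the same trace by applying $(2\pi)^{-3}\int dk$ to $\hat u-\hat q(p)/D$, we find
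\begin{equation}\label{stm}
(T\hat q)(p)=\frac1{2\pi^2}\int\frac{\hat f(k,p)}{D(k,p)}\,dk .
\end{equation}
By dominated convergence this also holds for $\kappa=0$.

Since $\int D^{-2}dk=\pi^2/\sqrt E$, we have $\sqrt E\,|T\hat q|^2\le C\int|\hat f|^2dk$. The function $\hat q$ is a Schwartz function, and $\int\hat q\,dp_j=0$ because $q$ vanishes at triple collisions. Theorem~\ref{th:coercive} and the Schwarz inequality give
\begin{equation}\label{qbound}
\|\omega^{\alpha/2}E^{3/4}\hat q\|\le C\|\omega^{\alpha/2}\hat f\| .
\end{equation}
For $\kappa=1$ and $\alpha=0$, this and (\ref{uhat}) give $\|u\|\le C\|f\|$.

For $\kappa=0$ we use Hardy's inequality $\||x|^{-\gamma}v\|\le C\||p|^\gamma\hat v\|$, valid in $\R^d$ for $0\le\gamma<d/2$ \cite{herbst}. On the left of (\ref{qbound}) we have $\omega\ge1/(2E)$, and we apply it in $\R^{3n}$ with $\gamma=3/2-\alpha$. On the right we have $\omega^\alpha\le\sum_j|p_j|^{-2\alpha}$, and we apply it in each variable $p_j\in\R^3$ with $\gamma=\alpha$, exchanging position and momentum. The result is $\|\rho^{\alpha-3/2}q\|\le C\|\rho^\alpha Hu\|$.
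\end{proof}

\section{The Three-Body Parameter}\label{sec:5}

It remains to construct the zero energy solution used in Sec.~\ref{sec:2}. Let $h=-\Delta+V(x_1)+V(x_2)+W$ act on symmetric functions on $\R^6$.

\begin{theorem}\label{th:three}
Assume R1 and R2. There are a unique symmetric solution $\psi_2$ of $h\psi_2=0$ and a unique $w_0\in\mathbb C$ such that
\begin{equation}\label{asym}
\eps^{-2-is_0}\psi_2(x/\eps)-\varphi^-(x)-w_0\eps^{-2is_0}\varphi^+(x)\to0\quad\text{in }L^2_{loc}(\R^6)
\end{equation}
as $\eps\to0$. The convergence persists after applying $|x_j|\nabla_j$, and
\begin{equation}\label{loss}
\int|\im W|\,|\psi_2|^2=s_0(1-|w_0|^2)>0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Local estimates.} Let $h^\eps$ be the operator (\ref{ham}) for $N=2$. For small $\eps$, near a point of $X_1\setminus\{0\}$, only $V(x_1/\eps)$ is present. Write $u=\psi g$ with $\psi=\eps^{-1}\psi_1(x_1/\eps)$. Then $h^\eps u=-\psi^{-1}\operatorname{div}(\psi^2\nabla g)$, so integration by parts bounds $\|\psi\nabla g\|$ locally by $C(\|u\|+\|h^\eps u\|)$. Since $|x_1||\nabla\psi|\le C\psi$, scaling gives for large $r$
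\begin{equation}\label{loc}
\sum_j\bigl\||x_j|\nabla_ju\bigr\|_{S_r}\le C\bigl(\|u\|_{S_r'}+r^2\|hu\|_{S_r'}\bigr).
\end{equation}
The function $\psi$ is comparable to $1/r_*$, where $r_*=(x_1^2+\eps^2)^{1/2}$. From $\operatorname{div}(x_1r_*^{-5/2})\ge r_*^{-5/2}/2$ in $\R^3$ we get $\|r_*^{-5/4}g\|\le4\|r_*^{-1/4}\nabla g\|$ for compactly supported $g$. So $r_*^{-1/4}u$ obeys the same local bound, and no mass concentrates on $X_1$.

Consequently, if $u^\eps$ is bounded and $h^\eps u^\eps\to0$ in $L^2_{loc}(\{\rho>0\})$ as $\eps\to0$, then a subsequence of $u^\eps$ converges strongly in this space. Testing with $b\psi$, as in Sec.~\ref{sec:2}, shows that the limit solves $Hu=0$ in $\{\rho>0\}$.

\emph{Approximate solutions.} For a large fixed $r_0$ put
\[
\tilde\varphi^\pm=\chi_{r_0}\,|x_1|\psi_1(x_1)\,|x_2|\psi_1(x_2)\,\varphi^\pm .
\]
Near $X_1$ the function $B=|x_1|\varphi^\pm$ is smooth in $y$ and in polar coordinates for $x_1$. By (\ref{s0}) its radial derivative vanishes at $x_1=0$. Hence its derivatives normal to $X_1$ are $O(|x_1|\rho^{-3})$, and $\Delta B=O(\rho^{-3})$. For large $\rho$ the function $h\tilde\varphi^\pm$ is therefore $O(\rho^{-3})$ and is supported within a fixed distance of $X_1\cup X_2$. Thus
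\begin{equation}\label{resid}
\|\tilde\varphi^\pm\|_{S_r}\le Cr,\qquad\|h\tilde\varphi^\pm\|_{S_r}\le Cr^{-3/2}.
\end{equation}
By dominated convergence $\eps^{-2\pm is_0}\tilde\varphi^\pm(x/\eps)\to\varphi^\pm$ in $L^2_{loc}$, also after applying $|x_j|\nabla_j$.

\emph{An a priori bound.} Let $Z$ be the space of symmetric functions with the norm $\|f\|_Z=\|(1+\rho)^{5/4}f\|$, and put $m_u(r)=r^{-1}\|u\|_{\{\rho<r\}}$ for $r\ge1$. Call $u$ \emph{moderate} if $m_u(r)=O(r^{1/4})$ and $hu\in Z$. For moderate $u$ define $c^\pm(u)$ by
\begin{equation}\label{wronsk}
\pm2is_0\,c^\mp(u)=\int(\tilde\varphi^\pm hu-u\,h\tilde\varphi^\pm)=\lim_{r\to\infty}\int u\,[\Delta,\chi_r]\tilde\varphi^\pm .
\end{equation}
The first integral converges by (\ref{resid}). Rescaling the second shows that $c^\pm(\tilde\varphi^\pm)=1$ and $c^\mp(\tilde\varphi^\pm)=0$. We claim that there are $C$ and $R$ such that every moderate $u$ with $c^\pm(u)=0$ satisfies
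\begin{equation}\label{fred}
\sup_{r\ge1}r^{1/8}m_u(r)\le C\bigl(\|hu\|_Z+\|u\|_{\{\rho<R\}}\bigr).
\end{equation}

It suffices to prove this with $r^{1/8}$ replaced by $\varpi(r)=\min(r^{1/8},Kr^{-1/3})$, uniformly in $K\ge1$. If that fails, there are $u_l$ and weights $\varpi_l$ with $\sup\varpi_lm_{u_l}=1$ and $\|hu_l\|_Z+\|u_l\|_{\{\rho<l\}}\to0$. The supremum is attained at some $r_l$, and $r_l\to\infty$. Put $v_l(x)=\varpi_l(r_l)r_l^2u_l(r_lx)$. Then
\[
\|v_l\|_{\{\rho<1\}}=1,\qquad\|v_l\|_{\{\rho<r\}}\le\max(r^{7/8},r^{4/3})\quad(r\ge1/r_l),
\]
and $h^{1/r_l}v_l\to0$ in $L^2_{loc}(\{\rho>0\})$. By the local estimates a subsequence converges to a solution $v\ne0$ of $Hv=0$ in $\{\rho>0\}$ with the same bounds. Expand $v$ in the eigenbasis from Step 3 in Sec.~\ref{sec:3}. The bounds exclude all eigenvalues greater than $1$, so $v$ is a combination of $\varphi^+$ and $\varphi^-$.

On the other hand, $c^\pm(u_l)=0$ and (\ref{resid}) give
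\begin{align*}
\varpi_l(r_l)\Bigl|\int u_l[\Delta,\chi_{r_l}]\tilde\varphi^\pm\Bigr|
&=\varpi_l(r_l)\Bigl|\int\chi_{r_l}(\tilde\varphi^\pm hu_l-u_lh\tilde\varphi^\pm)\Bigr|\\
&\le Cr_l^{-1/8}\|hu_l\|_Z+Cr_l^{-1/2}\to0 .
\end{align*}
Hence $\int v[\Delta,\chi_1]\varphi^\pm=0$, so both coefficients of $v$ vanish. This contradiction proves (\ref{fred}).

\emph{Existence and uniqueness.} Let $Y$ be the Banach space of symmetric $\zeta$ with finite norm $\sup r^{1/8}m_\zeta(r)+\|h\zeta\|_Z$. By (\ref{fred}) every moderate $u$ has the form $c^-\tilde\varphi^-+c^+\tilde\varphi^++\zeta$, with $c^\pm=c^\pm(u)$ and $\zeta\in Y$. By (\ref{loc}), $\eps^{-2}\zeta(x/\eps)\to0$ in $L^2_{loc}$, also after applying $|x_j|\nabla_j$. If $hu=0$, we may therefore let $r\to\infty$ in $\im\int(1-\chi_r)\bar u\,hu=0$. This gives
\begin{equation}\label{flux3}
\int|\im W|\,|u|^2=s_0\bigl(|c^-|^2-|c^+|^2\bigr).
\end{equation}
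If $c^-=0$, then $u$ vanishes on an open set by R2. By unique continuation for Schr\"odinger operators with bounded potentials \cite{rs}, $u=0$.

It follows that
\begin{equation}\label{iso}
h:\ Y\oplus\mathbb C\tilde\varphi^+\to Z
\end{equation}
is injective. Its range is closed by (\ref{fred}), since restriction to a ball is compact on $Y$. A functional that annihilates the range is given by a symmetric $u$ with $(1+\rho)^{-5/4}u\in L^2$, $hu=0$ and $\int u\,h\tilde\varphi^+=0$. Such a $u$ is moderate and has $c^-(u)=0$, so it vanishes. Hence (\ref{iso}) is a bijection.

Let $\tilde u$ be the preimage of $h\tilde\varphi^-$ under (\ref{iso}), and put $\psi_2=\tilde\varphi^--\tilde u$ and $w_0=c^+(\psi_2)$. Then (\ref{asym}) holds, and (\ref{loss}) follows from (\ref{flux3}) and unique continuation. Any solution that satisfies (\ref{asym}) is moderate and has $c^-=1$. This gives uniqueness.
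\end{proof}

Finally, let $W=W_0+gW_1$ as in Theorem~\ref{th:elastic}. The space $Y$ does not depend on $g$, and $W_1$ is a compact perturbation of (\ref{iso}). By the analytic Fredholm theorem $\psi_2$ and $w_0$ are meromorphic in $g\in\mathbb C$. For real $g$ outside a discrete set, (\ref{flux3}) gives $|w_0(g)|=1$. So $w_0$ has no real poles and has modulus one on the whole real axis, as stated in Theorem~\ref{th:elastic}.

\end{document}
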